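\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\K}{\mathbb K}
\newcommand{\JS}{\mathcal Z}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Finite presentations of C*-algebras]
{Finite presentations of C*-algebras, and the Higman and Boone--Higman theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A C*-algebra is finitely presented if it is the universal solution of finitely many *-polynomial equations, in finitely many unknowns, with coefficients in $\mathbb Q(i)$. We prove that every recursively presented unital $\JS$-stable C*-algebra is finitely presented. In particular, so are the CAR algebra and the Jiang--Su algebra $\JS$. An arbitrary unital C*-algebra is recursively presented iff its stabilization is finitely presented. We deduce the C*-algebraic counterparts of Higman's embedding theorem and of the Boone--Higman conjecture. Turning to Mundici's word problem, we show that a primitive quotient of the Farey AF algebra $\fM_1$ is finitely presented iff its word problem is decidable, and we construct a finitely presented quotient of $\fM_1$ whose word problem is G\"odel incomplete.
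\end{abstract}

\maketitle

\section{Foreword}

Many basic C*-algebras are described by an infinite amount of data. The CAR algebra is given by infinitely many anticommutation relations, an Effros--Shen algebra $\mathfrak F_\theta$ by a continued fraction, and the Jiang--Su algebra $\JS$ by an inductive system \cite{js} or by countably many generators and relations \cite{jw}. In the examples of interest these data can be listed by a Turing machine.

Mundici \cite{mun} attached a word problem to every quotient of the Farey AF algebra $\fM_1$, by analogy with groups given by generators and relations. He proved that it is decidable for many primitive quotients. He also constructed a quotient for which it is \emph{G\"odel incomplete}, that is, recursively enumerable (r.e.) and undecidable. Fox \cite{fox} developed recursive presentations and word problems for general C*-algebras, where solving the word problem amounts to computing the norm.

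For groups, the central results of this subject concern \emph{finite} presentations. By the Novikov--Boone theorem, a finitely presented group can have an undecidable word problem. By Higman's theorem \cite{hig}, a finitely generated group is recursively presented iff it embeds in a finitely presented group. The Boone--Higman conjecture \cite{bh}, of which a proof was recently announced in \cite{oai}, says that its word problem is decidable iff it embeds in a finitely presented simple group.

This paper proves the counterparts of all three statements for C*-algebras. They follow from a stronger fact, in which no embedding is needed:
\begin{quote}
\emph{A unital $\JS$-stable C*-algebra is finitely presented iff it is recursively presented.}
\end{quote}
This is Corollary~\ref{cor:Z}. Here $\fA$ is \emph{$\JS$-stable} if $\fA\cong\fA\otimes\JS$, as is the case for all infinite-dimensional simple unital AF algebras and all simple algebras covered by the Elliott classification theorem. ``Finitely presented'' has its narrowest meaning: only polynomial equations over $\mathbb Q(i)$ are allowed, with no norm conditions and no functional calculus. To our knowledge the result is new already for the CAR algebra and for $\JS$.

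In Theorem~\ref{thm:stable} we show that an arbitrary unital $\fA$ is recursively presented iff $\K\otimes\fA$ is finitely presented, $\K$ being the algebra of compact operators on $\ell^2$. The Higman and Boone--Higman theorems are the two parts of Theorem~\ref{thm:higman}. By Corollary~\ref{cor:iso}, isomorphism of finitely presented C*-algebras is $\Sigma^1_1$-hard, whereas isomorphism of finitely presented groups is r.e. In Section~\ref{sec:farey} we return to the quotients of $\fM_1$. We prove there, for instance, that $\mathfrak F_\theta$ is finitely presented iff $\theta$ is a computable real.

The method is to place the whole run of a counter machine inside the algebra. Finitely many equations determine this run uniquely, and its existence forces any prescribed r.e.\ set of relations on operators commuting with the machine's ``clock''. In a tensor product, each factor can supply the clock that checks the relations of the other.

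Several ingredients are borrowed. Storing a sequence of generators along orthogonal full elements is the device used for the generator problem by Olsen and Zame \cite{oz} and by Thiel and Winter \cite{tw}. Our presentation of $\K$ is a variant of that of the standard Podle\'s sphere \cite{pod}. Coding the memory of a machine by real numbers is classical; see \cite{moo}. Machines have been encoded in *-algebras, by way of groups, in \cite{msz}. The simple algebras of Section~\ref{sec:higman} are Kumjian's \cite{kum}. We use no embedding theorem for groups.

We assume the basic theory of C*-algebras, and refer to \cite{min} for counter machines. Algebras are separable and nonzero, and $\otimes$ is the maximal tensor product.

\section{Finite and recursive presentations}

By a \emph{polynomial} we mean a noncommutative *-polynomial over $\mathbb Q(i)$. For unital algebras, constant terms are allowed and representations are unital. For nonunital algebras there are no constant terms.

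\begin{definition}
A C*-algebra $\fB$ is \emph{finitely presented} if it has generators $z_1,\dots,z_m$ satisfying a finite system of polynomial equations with the following property: for every solution $z'_1,\dots,z'_m$ of the system in bounded operators on a Hilbert space, the map $z_j\mapsto z'_j$ extends to a representation of $\fB$.
\end{definition}

\begin{definition}
Let $a=(a_0,a_1,\dots)$ be a finite or infinite sequence generating the unital C*-algebra $\fA$. The values $f(a)$ of polynomials $f$ are the \emph{rational points} of $\fA$. We call $a$ a \emph{recursive presentation} if $\{f:\|f(a)\|<1\}$ is r.e., and we call $\fA$ \emph{recursively presented} if it has such a sequence. We say that $a$ has \emph{computable norm} if $\|f(a)\|$ can be computed from $f$ to any precision. A sequence $(y_n)$ in $\fA$ is \emph{computable from $a$} if, given $n$ and $m$, one can compute a rational point within $2^{-m}$ of $y_n$.
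\end{definition}

By \cite[Theorem 3.3]{fox} (see also \cite{fnt}), $a$ is a recursive presentation iff $\fA$ is the universal algebra on $a$ subject to an r.e.\ list of conditions $\|f(a)\|\le r$, with $r$ rational, which includes a bound for each generator. This equivalence is effective. We will use the following elementary facts.

\begin{itemize}
\item[(F1)] The generators of a unital finitely presented algebra form a recursive presentation. Tensor products and infinite tensor powers of recursively presented algebras are recursively presented.
\item[(F2)] If $y$ is computable from a recursive presentation $a$, then $y$ is a recursive presentation of the algebra it generates, with computable norm if $a$ has computable norm. If $y$ generates $\fA$, then $a$ is computable from $y$, by exhaustive search.
\item[(F3)] Computability is preserved by algebraic operations, effectively convergent series, and functional calculus with computable functions. In particular, every projection is unitarily equivalent to a computable one.
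\end{itemize}
Let
\[
\omega(t)=\sqrt{1-t^2}+it\qquad(-1\le t\le1).
\]
If $\|y\|\le N$, then $y=N(\im v+i\im v')$ for the unitaries $v=\omega(\re y/N)$ and $v'=\omega(\im y/N)$. This gives:
\begin{itemize}
\item[(F4)] A recursive presentation can be replaced by one that is computable from it, consists of unitaries, and has finitely many prescribed computable elements among its rational points. Finite sequences remain finite.
\end{itemize}

The next lemma, due to Fox \cite{fox}, is the analogue of Kuznetsov's theorem on simple groups. Compare \cite[Theorem 8.1]{mun}.

\begin{lemma}\label{lem:kuz}
A recursive presentation of a simple unital C*-algebra has computable norm.
\end{lemma}

\begin{proof}
For a rational point $y$ and a rational $r\ge0$, we have $\|y\|>r$ iff $z=(y^*y-r^2)_+$ is nonzero, iff $\|1-\sum_j y_jzy'_j\|<1$ for some rational points $y_j,y'_j$. This is an r.e.\ condition.
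\end{proof}

\section{Checking infinitely many relations with finitely many equations}
\label{sec:machine}

In this section $a$ is a recursive presentation of $\fA$ consisting of unitaries. Let $F$ be the free group on letters $\mathsf a_j$, one for each $a_j$. Let $R$ be the set of elements of the group *-algebra $\mathbb CF$ with coefficients in $\mathbb Z[i,1/2]$. Elements of $\mathbb CF$ can be evaluated at any sequence of unitaries indexed like $a$.

\subsection*{The machine}
We operate on triples $(\mu,\alpha,\pi)\in R\times R\times\mathbb N$, starting from $(1,0,0)$. The \emph{instructions} are the idle instruction and the assignments
\[
\mu:=1,\ i\mu,\ \mu/2,\ \mathsf a_\pi\mu,\ \mathsf a_\pi^*\mu;\qquad
\alpha:=0,\ \alpha+\mu,\ 2\alpha;\qquad \pi:=\pi\pm1 .
\]

\begin{lemma}\label{lem:program}
There is a computable infinite sequence of instructions such that:
\begin{itemize}
\item[(i)] at all times $\pi$ is the index of a generator, $\|\mu(a)\|\le1$ and $\|\alpha(a)\|\le1$;
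\item[(ii)] every $f\in R$ with $\|f(a)\|<1$ occurs as a value of $\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Enumerate these $f$ and treat each in turn. Write $f=2^{-m}(g_1+\dots+g_N)$, where each $g_j$ is an element of $F$ times a power of $i$. Choose $m'\ge m$ with $2^{m'}\ge N$. Set $\alpha$ to $0$. For each $j$, build $2^{-m'}g_j$ in $\mu$ and add it to $\alpha$. Then double $\alpha$ exactly $m'-m$ times.
\end{proof}

Consider machines with states $0,\dots,L$ and finitely many counters holding natural numbers, in which each state carries an instruction. One step executes the instruction of the current state, changes the state, and changes each counter by $-1$, $0$ or $1$. These changes depend only on the current state and on which counters are empty. Counter machines simulate Turing machines \cite{min}. Hence some such machine, started in state $0$ with empty counters, executes the sequence of Lemma~\ref{lem:program} interspersed with idle instructions. Fix one. If $a$ is finite we also arrange that the state determines $\pi$.

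Let $\ell(n),\mu(n),\alpha(n),\pi(n)$ be the state and the triple at time $n$. For a counter holding $m$ at time $n$, put
\[
c(n)=2^{-m},\qquad
w(n)=\begin{cases}(1-2^{-m})^{-1}&\text{if }m>0,\\ 0&\text{if }m=0.\end{cases}
\]
Thus $w(1-c)$ equals $0$ if the counter is empty, and $1$ otherwise.

The \emph{registers} $b_1,\dots,b_k$ are $\ell$, the pair $c,w$ of each counter, and $\re\mu$, $\im\mu$, $\re\alpha$, $\im\alpha$. Their values $b_j(n)$ are self-adjoint elements of $\mathbb CF$, and the $b_j(0)$ are rational scalars. By Lagrange interpolation, for each register $b_j$ other than the $w$'s there is a polynomial $b_j^+(b_1,\dots,b_k,x)$ such that
\begin{equation}\label{eq:next}
b_j(n+1)=b_j^+\bigl(b_1(n),\dots,b_k(n),\mathsf a_{\pi(n)}\bigr)\quad\text{for all }n.
\end{equation}
The polynomials $\ell^+$ and $c^+$ involve only $\ell$, the $c$'s and the $w$'s.

\subsection*{The rules}
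Let $\varepsilon=1/(k+1)$ and $\delta=\varepsilon/(L+2)$, so that $\|\delta\, b_j(n)(a)\|\le\varepsilon$. Define unitaries of $\fA$ by $u_j(n)=\omega(\delta\, b_j(n)(a))$ for $1\le j\le k$, and
\[
u_0(0)=1,\qquad u_0(n+1)=\omega\Bigl(\sum_{j=0}^k(1-\re u_j(n))\Bigr).
\]
This makes sense: since $1-\sqrt{1-t^2}\le t^2$, induction shows that the sum has norm at most $(k+1)\varepsilon^2=\varepsilon$. The purpose of $u_0$ is to remove the sign ambiguity in recovering a unitary from its imaginary part.

Now take unknowns $u_0,\dots,u_k,x$ and use the abbreviations
\[
b_j=\delta^{-1}\im u_j\quad(0\le j\le k),\qquad
b_0^+=\delta^{-1}\sum_{j=0}^k(1-\re u_j),\qquad b_0(0)=0 .
\]
In this way $\ell,c,w,\mu,\alpha$ and the $b_j^+$ become polynomials in the unknowns.

\begin{definition}
A \emph{track} consists of a Hilbert space $H$ together with
\begin{itemize}
\item finitely many operators $\sigma_i$ on $H$ with $\bigcap_i\ker\sigma_i=0$;
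\item a sequence $a'$ of unitaries on $H$, indexed like $a$, commuting with the $\sigma_i$;
\item a closed subspace $H_0$ reducing $a'$, on which $C^*(a')$ acts faithfully.
\end{itemize}
Let $H_{n+1}$ be the closed span of the spaces $\sigma_iH_n$. Each $H_n$ reduces $a'$. An operator $x$ on $H$ is an \emph{input} if, for every $n$, the operators $x$ and $x^*$ agree on $H_n$ with $a'_{\pi(n)}$ and its adjoint. The \emph{rules} are the following conditions on unitaries $u_0,\dots,u_k$ and an operator $x$ on $H$:
\begin{itemize}
\item[(R1)] $b_j=b_j(0)$ on $H_0$, for $0\le j\le k$;
\item[(R2)] $b_j\sigma_i=\sigma_ib_j^+$, for all $i$ and all $b_j$ $(0\le j\le k)$ other than the $w$'s;
\item[(R3)] $w(1-c)^2=1-c$ and $w^2(1-c)=w$, for each counter.
\end{itemize}
\end{definition}

The spaces $H_n$ need not be orthogonal, and $a'$ is not assumed to satisfy any relation of $\fA$.

\begin{lemma}\label{lem:machine}
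For any track the following hold.
\begin{itemize}
\item[(a)] If the rules are satisfied, then $\ell$ and all $c,w$ act on $H_n$ as the scalars $\ell(n),c(n),w(n)$.
\item[(b)] If, in addition, $x$ is an input, then $a\mapsto a'$ extends to a representation $\rho$ of $\fA$, and $u_j=\rho(u_j(n))$ on $H_n$ for all $j$ and $n$.
\item[(c)] Conversely, suppose that $a'=\rho(a)$ for a representation $\rho$, that $H$ is the orthogonal sum of the $H_n$, and that $x$ is an input. Then the unitaries $u_j=\bigoplus_n\rho(u_j(n))|_{H_n}$ satisfy the rules.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The case $n=0$ is (R1). If the statement holds for $n$, then (R2) and \eqref{eq:next} give it for $\ell$ and $c$ on $H_{n+1}$. On that space $1-c$ is thus a scalar $\lambda$. If $\lambda\ne0$, the first equation of (R3) gives $w=1/\lambda$ there. If $\lambda=0$, the second gives $w=0$.

\smallskip
(b) We first show that $b_j=b_j(n)(a')$ on $H_n$ for $1\le j\le k$. For $n=0$ this is (R1), and for the $w$'s it is (a). Assume it holds for $n$. Since $H_n$ reduces $a'$ and $x$ is an input, for $\xi\in H_n$ and any register other than the $w$'s we have
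\[
b_j\sigma_i\xi=\sigma_ib_j^+\xi=\sigma_i\,b_j(n+1)(a')\,\xi=b_j(n+1)(a')\,\sigma_i\xi .
\]
This completes the induction.

\smallskip\noindent
\emph{Claim 1: The map $a\mapsto a'$ extends to a representation $\rho$.}

Since the $u_j$ are unitary, the operator $\alpha$ has norm at most $M=2/\delta$. Let $f\in R$ satisfy $\|f(a)\|<1$, and choose $n$ with $f=\alpha(n)$. Then $f(a')$ has norm at most $M$ on $H_n$, so
\[
z=\bigl(f(a')^*f(a')-M^2\bigr)_+\in C^*(a')
\]
vanishes on $H_n$. As $z$ commutes with the $\sigma_i$, every product of $n$ of the $\sigma_i$ annihilates $zH_0$. The $\sigma_i$ have trivial common kernel, so $zH_0=0$. By faithfulness $z=0$, that is, $\|f(a')\|\le M$.

Scaling by powers of $2$ gives $\|f(a')\|\le2M\|f(a)\|$ for all $f\in R$. By continuity in the coefficients, the same holds on $\mathbb CF$. So $f(a)\mapsto f(a')$ is well defined and extends continuously to a *-homomorphism.

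\smallskip\noindent
\emph{Claim 2: $u_j=\omega(\delta b_j)$ for $0\le j\le k$.}

Let $T=\sum_{j=0}^k(1-\re u_j)$. By (R2), $(\im u_0)\sigma_i=\sigma_iT$. Both $\im u_0$ and $T$ are self-adjoint, whence
\[
\sigma_i(T-1)_+=(\im u_0-1)_+\,\sigma_i=0\quad\text{for all }i.
\]
Therefore $T\le1$. Each summand of $T$ is positive, so $\re u_j\ge0$ for every $j$. The claim follows.

\smallskip
For $j\ge1$, Claim 2 gives $u_j=\rho(u_j(n))$ on $H_n$. By (R1) it gives $u_0=1$ on $H_0$. If $u_0=\rho(u_0(n))$ on $H_n$, then (R2) shows that $\delta b_0=\rho(\sum_j(1-\re u_j(n)))$ on $H_{n+1}$, and so $u_0=\rho(u_0(n+1))$ there.

\smallskip
(c) Each $\sigma_i$ maps $H_n$ into $H_{n+1}$ and commutes with $\rho(\fA)$. So the rules reduce to \eqref{eq:next} and the definitions of $w(n)$ and $u_j(n)$.
\end{proof}

\subsection*{Weights}
The unitaries $u_j$ will not belong to the algebra being presented, but suitably damped copies of them will. Let $h\ge0$ act on a Hilbert space $G$, and let $H=\overline{hG}$. We extend operators on $H$ by zero on $H^\perp$. By polar decomposition, the solutions of
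\begin{equation}\label{eq:weight}
U^*U=UU^*=h^2
\end{equation}
are precisely the operators $U=uh$ with $u$ a unitary on $H$ commuting with $h$.

Let $f$ be a polynomial in such unitaries $u$, and possibly in further operators commuting with $h$. For $N\ge1$ large enough, $h^Nf$ can be written as a polynomial $\widehat f$ in $h$, the $U$'s and these further operators. Let $g$ be another such polynomial, treated with the same $N$. The operator $h$ is injective on $H$ and has dense range in $H$. So for any operators $\sigma$ on $H$ and $e$ on $G$,
\begin{align*}
f\sigma=\sigma g\text{ on }H&\iff \widehat f\sigma h^N=h^N\sigma\widehat g,\\
f=0\text{ on }\overline{heG}&\iff\widehat fe=0,\\
f=0\text{ on }H&\iff\widehat f=0 .
\end{align*}
Thus, when $H_0=\overline{heG}$, the rules are equivalent to finitely many polynomial equations without constant terms. We call these the \emph{weighted rules}.

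\section{Finite presentations of stabilizations}

\begin{theorem}\label{thm:stable}
A unital C*-algebra $\fA$ is recursively presented iff $\K\otimes\fA$ is finitely presented.
\end{theorem}

\begin{proof}
Let $e_{mn}$ $(m,n\ge0)$ be the matrix units of $\K$. If $\K\otimes\fA$ is finitely presented, its unitization is recursively presented. By (F3) there is a computable projection $p$ unitarily equivalent to $e_{00}\otimes1$. The corner determined by $p$ is isomorphic to $\fA$, and the compressions of the rational points form a recursive presentation of it.

Conversely, let $a$ be a recursive presentation of $\fA$ by an infinite sequence of unitaries. We use the unknowns $h,t,e,X,Y,J,U_0,\dots,U_k$, and introduce the equations in three groups. The first is
\begin{equation}\label{eq:K}
\begin{gathered}
h=h^*,\qquad e=e^*=e^2=he,\qquad 2ht=th,\\
t^*t=h^2,\qquad tt^*=4(h^2-e).
\end{gathered}
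\end{equation}

\noindent
\emph{Claim: For any solution of \eqref{eq:K} on $G$, the operators $h,t,e$ and their adjoints vanish on the orthogonal complement of $H=\overline{hG}$, and $H$ can be identified with $\ell^2\otimes eG$ so that}
\begin{equation}\label{eq:Kmodel}
h=\sum_n2^{-n}e_{nn}\otimes1,\qquad t=\sum_n2^{-n}e_{n+1,n}\otimes1,\qquad e=e_{00}\otimes1 .
\end{equation}

Indeed, in the polar decomposition $t=S|h|$, the operator $S$ is an isometry of $H$ onto $H\ominus eG$, and $2hS=Sh$. Hence $h=2^{-n}$ on $S^neG$, and $\|h\xi\|\le2^{-n}\|h\|\,\|\xi\|$ for $\xi\in S^nH$. Since $h$ is injective on $H$, we get $\bigcap_nS^nH=0$. The Wold decomposition of $S$ now gives the claim.

\smallskip
The second group consists of \eqref{eq:weight} for each of $X=xh$, $Y=yh$ and $U_j=u_jh$, and of the weighted rules for the single operator $\sigma=t$ and $H_0=eG$. Since $x$ and $y$ commute with $h$, we can write $x=\sum e_{nn}\otimes x_n$ and $y=\sum e_{nn}\otimes y_n$, with $x_n,y_n$ unitary. Setting $a'_j=1\otimes y_j$ we obtain a track, in which $H_n$ is the range of $e_{nn}\otimes1$. By Lemma~\ref{lem:machine}(a), $\ell=\ell(n)$ on $H_n$.

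The third group makes $x$ an input. Let $\chi_-,\chi_0,\chi_+$ be polynomials in $\ell$ interpolating the indicator functions of the states whose instruction respectively lowers, keeps, or raises $\pi$. We impose
\begin{equation}\label{eq:pointer}
J=e+\bigl(t^*J\widehat\chi_-+J\widehat\chi_0+tJ\widehat\chi_+\bigr)t^*,\qquad YJh=hJX .
\end{equation}
The first equation says that $J=0$ on $H^\perp$ and $J=1$ on $H_0$, and it determines $J$ on $H_{n+1}$ from $J$ on $H_n$. Its unique solution is
\begin{equation}\label{eq:J}
J=\sum_n\gamma_n\,e_{\pi(n),n}\otimes1,
\end{equation}
for constants $\gamma_n$ that do not depend on the solution and satisfy $0<\gamma_{n+1}\le2^{-n}\gamma_n$. In particular the series converges in norm. The second equation is equivalent to $yJ=Jx$, that is, to $x_n=y_{\pi(n)}$ for all $n$. So it says that $x$ is an input.

By Lemma~\ref{lem:machine}(b), $a_j\mapsto y_j$ extends to a representation $\rho$ of $\fA$ on $eG$. Moreover, the whole solution is the image under $\mathrm{id}\otimes\rho$ of the elements of $\K\otimes\fA$ given by \eqref{eq:Kmodel}, \eqref{eq:J} and
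\[
X=\sum_n2^{-n}e_{nn}\otimes a_{\pi(n)},\quad
Y=\sum_n2^{-n}e_{nn}\otimes a_n,\quad
U_j=\sum_n2^{-n}e_{nn}\otimes u_j(n).
\]
These elements satisfy all the equations, by Lemma~\ref{lem:machine}(c) applied in a faithful representation. They generate $\K\otimes\fA$, because $h$ and $t$ generate $\K\otimes1$, and $Y$ then yields every $e_{nn}\otimes a_n$.
\end{proof}

\section{Finite presentations of $\JS$-stable algebras}

An algebra with a faithful tracial state contains no copy of $\K$. We therefore replace the shift $t$ by several operators that are only jointly injective.

Fix a simple, unital, recursively presented $\fD\ne\mathbb C$, and let $\fE=\fD^{\otimes\infty}$. Trailing tensor factors equal to $1$ will be omitted. Choose a self-adjoint rational point of $\fD$, of norm at most $1$, whose positive part $p$ and negative part $q$ are both nonzero. There are finitely many computable elements $v_i,r_j\in\fD$ with
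\[
\sum_iv_i^*q^4v_i=1=\sum_jr_j^*p^4r_j .
\]
Indeed, by simplicity some rational points make these sums invertible, and we multiply them on the right by the inverse square roots of the sums.

Since $pq=0$, the elements $h_n=2^{-n}q^{\otimes n}\otimes p$ of $\fE$ $(n\ge0)$ are pairwise orthogonal. The \emph{clock} of $\fE$ is the finite family of computable elements consisting of $h=\sum_nh_n$, $e=h_0$, the $r_j$, and
\[
s_{ij}=4\sum_nh_{n+1}(1^{\otimes n}\otimes v_ip^2\otimes r_j)h_n,\qquad
s'_j=\sum_nh_{n+1}(1^{\otimes n}\otimes r_j^*)h_n .
\]
It satisfies the equations
\begin{equation}\label{eq:clock}
\sum_jr_j^*e^*h^2er_j=1,\qquad\sum_{i,j}s_{ij}^*h^2s_{ij}=h^6 .
\end{equation}
The first holds because $e^*h^2e=p^4$. By orthogonality, the left side of the second is
\[
\sum_n16\cdot16^{-(n+1)}\,h_n\bigl((q^4)^{\otimes n}\otimes p^4\bigr)h_n=\sum_nh_n^6 .
\]

\begin{lemma}\label{lem:clock}
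Let $h\ge0$, $e,r_j,s_{ij},s'_j$ be any operators on a Hilbert space $G$ satisfying \eqref{eq:clock}. Let $\sigma$ range over the operators $hs_{ij}h$ and $hs'_jh$. Put $H=\overline{hG}$ and $H_0=\overline{heG}$, and let $H_{n+1}$ be the closed span of the spaces $\sigma H_n$.
\begin{itemize}
\item[(a)] The operators $\sigma$ have trivial common kernel in $H$. An operator that commutes with the given operators and their adjoints, and vanishes on $H_0$, is zero.
\item[(b)] If the given operators are the image of the clock under a representation of $\fE$, then $H_n=\overline{h_nG}$. Hence $H$ is the orthogonal sum of the $H_n$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $\sum(hs_{ij}h)^*(hs_{ij}h)=h^8$, which is injective on $H$. If $z$ is an operator as in the second statement, then $z=\sum_jr_j^*e^*h(zhe)r_j=0$.

(b) The case $n=0$ follows from $he=h_0^2$. Each $\sigma h_n$ has its range in $h_{n+1}G$. On the other hand,
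\[
\sum_j(hs'_jh)\,h_n\,(1^{\otimes n}\otimes pr_j)
\]
is a positive multiple of $(q^5)^{\otimes n}\otimes q^2\otimes p^2$, whose range has the same closure as that of $h_{n+1}$. Now use induction.
\end{proof}

\begin{lemma}\label{lem:fg}
If $\fA$ is unital and recursively presented, then $\fA\otimes\fE\otimes\fE$ is generated by finitely many computable elements.
\end{lemma}

\begin{proof}
Let $\fC\subseteq\fE$ be the unital C*-algebra generated by the clock. Define elements of $\fC$ by $d_0=hee^*h$ and $d_{n+1}=\sum_\sigma\sigma d_n\sigma^*$. Then $h_md_n=0$ for $m\ne n$. In any nonzero representation of $\fC$, the range of $d_n$ has closure $H_n$, which is a nonzero subspace of $H$ by Lemma~\ref{lem:clock}(a). Thus $hd_n$ lies in no proper ideal of $\fC$, and $1$ is a finite sum of elements of $\fC\,hd_n\,\fC$.

Let $a$ be a recursive presentation of $\fA$ by unitaries. The element $g=\sum_na_n\otimes h_n$ of $\fA\otimes\fE$ is computable, and $g(1\otimes d_n)=a_n\otimes hd_n$. So $g$ and the clock generate an algebra containing $\fA\otimes1$. Apply the same argument to each of the two copies of $\fE$ in place of $\fA$, using the clock of the other copy. The two clocks and the three elements $g$ so obtained generate $\fA\otimes\fE\otimes\fE$.
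\end{proof}

\begin{theorem}\label{thm:main}
Let $a$ be a recursive presentation of a unital C*-algebra $\fA$, and let $\fD\ne\mathbb C$ be simple, unital and recursively presented. Then $\fA\otimes\fD^{\otimes\infty}$ is finitely presented, on generators from which $a\otimes1$ is computable. For fixed $\fD$, the equations can be computed from a Turing machine enumerating $\{f:\|f(a)\|<1\}$.
\end{theorem}

\begin{proof}
Let $\fB_1=\fA\otimes\fE\otimes\fE$ and $\fB_2=\fE\otimes\fE$. Since $\fE^{\otimes4}\cong\fE$, it suffices to present $\fB_1\otimes\fB_2$. By Lemma~\ref{lem:fg}, (F2) and (F4), each $\fB_\nu$ has a recursive presentation by a \emph{finite} sequence $z^\nu$ of unitaries, such that the clock of its last factor and the element $h^{1/2}$ are rational points. Fix polynomials in $z^\nu$ expressing this clock, the one for $h$ having the form $f^*f$. We call these polynomials \emph{clock $\nu$}.

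Our system consists of the following equations.
\begin{itemize}
\item[(i)] The members of $z^1$ and $z^2$ are unitary, and those of $z^1$ commute with those of $z^2$.
\item[(ii)] Both clocks satisfy \eqref{eq:clock}.
\item[(iii)] For $(\nu,\nu')=(1,2)$ and $(2,1)$, take the machine of Section~\ref{sec:machine} for the presentation $z^\nu$ of $\fB_\nu$, and new unknowns $U^\nu_j$. Impose on them \eqref{eq:weight} and the weighted rules, with $h$, $e$ and the $\sigma$'s coming from clock $\nu'$. In these rules substitute for $x$ the polynomial
\[
x=\sum_{m=0}^L\chi_m(\ell)\,z^\nu_{\pi_m}.
\]
Here $\chi_m$ interpolates the indicator function of the state $m$, and $\pi_m$ is the value of $\pi$ determined by that state.
\end{itemize}
Consider any solution on a Hilbert space $G$.

\smallskip\noindent
\emph{Claim 1: The operators $z^\nu$ define a representation $\rho_\nu$ of $\fB_\nu$, for $\nu=1,2$.}

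Form $H$, $H_0$ and the $\sigma$'s from clock $\nu'$. By (i), $C^*(z^\nu)$ commutes with this clock and its adjoints, so $H$ and $H_0$ reduce it. By Lemma~\ref{lem:clock}(a), restriction of $C^*(z^\nu)$ from $G$ to $H_0$ is faithful, and we have a track with $a'=z^\nu|_H$. By Lemma~\ref{lem:machine}(a), $\ell=\ell(n)$ on $H_n$, so $x$ is an input. By Lemma~\ref{lem:machine}(b), $z^\nu|_H$ defines a representation of $\fB_\nu$. By faithfulness, so does $z^\nu$.

This argument used only positivity of $h$ and the equations \eqref{eq:clock} for clock $\nu'$. Hence the two cases of the claim do not depend on each other.

\smallskip
The commuting representations $\rho_1,\rho_2$ define a representation $\rho$ of $\fB_1\otimes\fB_2$. Let $u_j^\nu(n)\in\fB_\nu$ be the unitaries of Section~\ref{sec:machine}, and define elements of $\fB_1\otimes\fB_2$ by
\[
V_j^1=\sum_nu_j^1(n)\otimes h_n,\qquad V_j^2=\sum_nh_n\otimes u_j^2(n).
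\]

\noindent
\emph{Claim 2: $U^\nu_j=\rho(V^\nu_j)$.}

By Claim 1, clock $\nu'$ comes from a representation of $\fE$. By Lemma~\ref{lem:clock}(b), $H$ is the orthogonal sum of the spaces $H_n=\overline{\rho_{\nu'}(h_n)G}$. By Lemma~\ref{lem:machine}(b), $U^\nu_j$ agrees on $H_n$ with $\rho_\nu(u^\nu_j(n))\rho_{\nu'}(h_n)$. Both sides of the claim vanish on $H^\perp$, so they are equal.

\smallskip
Thus every solution is the image of the generating family $(z^1,z^2,V^1,V^2)$ under a representation of $\fB_1\otimes\fB_2$. This family is itself a solution, by Lemmas \ref{lem:clock}(b) and \ref{lem:machine}(c) applied in a faithful representation. So we have a finite presentation. By (F2), $a\otimes1$ is computable from $z^1$. Every step of the construction is effective.
\end{proof}

\begin{corollary}\label{cor:Z}
A unital $\JS$-stable C*-algebra is finitely presented iff it is recursively presented. If it is simple, this holds iff it has a generating sequence with computable norm. The algebra $\JS$ and the CAR algebra are finitely presented.
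\end{corollary}

\begin{proof}
The algebra $\JS$ is simple and unital, and $\JS\cong\JS^{\otimes\infty}$ \cite{js}. It is recursively presented by \cite[\S5]{gol}. Apply Theorem~\ref{thm:main} with $\fD=\JS$, together with (F1) and Lemma~\ref{lem:kuz}. For the last statement take $\fA=\mathbb C$, and $\fD=\JS$ or $\fD=\mathbb M_2$.
\end{proof}

\begin{remark}
The hypothesis of $\JS$-stability cannot simply be dropped. The characters of a finitely presented unital algebra form a real algebraic set, which has finitely many connected components. So the algebra of continuous functions on the Cantor set is recursively presented but not finitely presented.
\end{remark}

\section{The Higman and Boone--Higman theorems}\label{sec:higman}

Let $a$ generate the unital C*-algebra $\fA$. A unital embedding of $\fA$ in a finitely presented algebra is \emph{effective} if the image of $a$ is computable from the generators of the finite presentation. Some such requirement is necessary in what follows, because all separable exact C*-algebras embed in the finitely presented simple algebra $\mathcal O_2$ \cite{kp}.

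\begin{theorem}\label{thm:higman}
Let $a$ be a generating sequence of a unital C*-algebra $\fA$.
\begin{itemize}
\item[(i)] $a$ is a recursive presentation iff $\fA$ embeds effectively in a finitely presented unital C*-algebra.
\item[(ii)] $a$ has computable norm iff $\fA$ embeds effectively in a finitely presented simple unital C*-algebra.
\end{itemize}
\end{theorem}

\begin{proof}
The ``if'' parts follow from (F1), (F2) and Lemma~\ref{lem:kuz}. For the rest of (i), apply Theorem~\ref{thm:main} to $\fA\otimes\mathbb M_2^{\otimes\infty}$. Now assume that $a$ has computable norm.

\smallskip\noindent
\emph{Claim 1: $\fA$ has a faithful state $\varphi$ such that $\varphi(f(a))$ is computable from $f$.}

Let $y_1,y_2,\dots$ be an effective list of the real parts of the rational points of norm less than $1$. The map $\psi\mapsto(2^{-j}\psi(y_j))_j$ is an affine homeomorphism of the state space onto a compact convex set $C\subseteq\ell^2$. Its projection $C_n$ on the first $n$ coordinates is within Hausdorff distance $2^{-n}$ of $C$.

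The support function of $C_n$ at $\lambda\in\mathbb Q^n$ is the maximum of the spectrum of $y=\sum_{j\le n}2^{-j}\lambda_jy_j$. This equals $\|y+N\|-N$ for any $N\ge\|y\|$, so it is computable. The Hausdorff distance of two compact convex sets in $\mathbb R^n$ is the uniform distance on the unit ball of their (Lipschitz) support functions. Hence we can find by search rational polytopes arbitrarily close to $C_n$. From these we compute finite sets $F_n$ of finitely supported rational vectors at Hausdorff distance less than $2^{-n}$ from $C$.

Starting from any point of $F_n$, choose effectively a point of $F_{n+1}$ within $2^{1-n}$ of it, and iterate. The limit lies in $C$, within $2^{2-n}$ of the starting point. In this way we get a dense, uniformly computable sequence of states $\psi_1,\psi_2,\dots$. Take $\varphi=\sum_m2^{-m}\psi_m$.

\smallskip\noindent
\emph{Claim 2: The universal unital C*-algebra $\fS$ generated by $\fA$ and by isometries $v_0,v_1,\dots$ subject to}
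\[
v_m^*\,y\,v_n=\delta_{mn}\,\varphi(y)1\qquad(y\in\fA)
\]
\emph{is simple and contains $\fA$.}

Let $\lambda$ be the sum of countably many copies of the GNS representation of $\varphi$, acting on $G$, with cyclic vectors $\xi_0,\xi_1,\dots$ for the summands. It is faithful, and its image contains no nonzero compact operator. Under these hypotheses, the Toeplitz--Pimsner algebra $\mathcal T$ of the Hilbert $\fA$-bimodule $G\otimes_{\mathbb C}\fA$ is simple and contains $\fA$ \cite[Proposition 2.1 and Theorem 2.8]{kum}.

The creation operators of the vectors $\xi_n\otimes1$ satisfy our relations, which gives a homomorphism $\fS\to\mathcal T$. Conversely, $\lambda(y)\xi_n\otimes y'\mapsto yv_ny'$ preserves inner products and the bimodule structure. By the universal property of $\mathcal T$ \cite[Theorem 3.4]{pim}, it induces the inverse homomorphism. This proves the claim.

\smallskip
It is enough to impose the relations of $\fS$ for rational points $y$. By Claim 1 they then amount to an r.e.\ list of norm conditions. So $a$ and the $v_n$ form a recursive presentation of $\fS$. By Theorem~\ref{thm:main}, the simple algebra $\fS\otimes\mathbb M_2^{\otimes\infty}$ is finitely presented, and $\fA$ embeds in it effectively.
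\end{proof}

\begin{corollary}
There is a finitely presented C*-algebra containing a copy of every recursively presented unital C*-algebra.
\end{corollary}

\begin{proof}
List effectively all r.e.\ sets of conditions $\|f\|\le1$ on a sequence of contractions, with $f$ having no constant term. Every recursively presented unital algebra is among the resulting universal algebras. Each of these is a retract of their nonunital free product, whose unitization is recursively presented. Apply Theorem~\ref{thm:higman}(i).
\end{proof}

\begin{corollary}\label{cor:iso}
The isomorphism problem for finitely presented C*-algebras is $\Sigma^1_1$-hard, even when the presentations are known to define unital AF algebras.
\end{corollary}

\begin{proof}
Isomorphism of computable Boolean algebras is $\Sigma^1_1$-complete \cite{gk}; this was applied to computable AF algebras in \cite[Theorem 12.7]{egm}. From a computable Boolean algebra with Stone space $\Omega$, Theorem~\ref{thm:main} computes a finite presentation of $C(\Omega)\otimes\mathbb M_2^{\otimes\infty}$. This AF algebra has centre $C(\Omega)$, so it determines the Boolean algebra.
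\end{proof}

\section{Finitely presented quotients of $\fM_1$ and G\"odel incompleteness}
\label{sec:farey}

We recall the setting of \cite[\S\S3--6]{mun}. The Murray--von Neumann classes of projections of $\fM_1$ are identified with the McNaughton functions: the continuous piecewise linear maps $[0,1]\to[0,1]$ with integer coefficients. These are exactly the functions $\mathsf f_\phi$ coded by formulas $\phi$ built from $0$ and one variable by the operations $1-x$ and $\min(1,x+y)$. A quotient $\fQ$ of $\fM_1$ corresponds to an ideal $\mathfrak i$ of McNaughton functions. Its \emph{word problem} asks, given $\phi$ and $\psi$, whether $|\mathsf f_\phi-\mathsf f_\psi|\in\mathfrak i$.

By \cite[Corollary 4.7]{mun}, the primitive quotients are the Effros--Shen algebras $\mathfrak F_\theta$, given by evaluation at an irrational $\theta$; the matrix algebras, given by evaluation at a rational; and Behncke--Leptin algebras $\mathcal A_{k,q}$. The last acts on $\mathbb C^k\oplus(\ell^2\otimes\mathbb C^q)$, is generated by the compact operators and $1\otimes\mathbb M_q$, and has $\mathbb M_q$ as a quotient.

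\begin{theorem}\label{thm:quot}
Let $\fQ$ be a quotient of $\fM_1$ with r.e.\ word problem. Then $\K\otimes\fQ$ is finitely presented. If $\fQ$ has no nonzero finite-dimensional representation, then $\fQ$ itself is finitely presented.
\end{theorem}

\begin{proof}
The matrix units given by the Bratteli diagram of $\fM_1$ form a recursive presentation. The summands at depth $d$ are indexed by the fractions $m/n$ obtained from $0/1$ and $1/1$ by inserting mediants $d$ times. A McNaughton function $\mathsf f$ that is linear between consecutive fractions is the class of a projection with ranks $n\,\mathsf f(m/n)$ \cite{mun88}. So from $\phi$ we can compute a sum $p_\phi$ of diagonal matrix units whose class is $\mathsf f_\phi$.

Ideals of AF algebras are generated by their projections. Hence adding the relations $p_\phi=0$ for $\mathsf f_\phi\in\mathfrak i$ gives a recursive presentation of $\fQ$, and Theorem~\ref{thm:stable} applies.

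If $\fQ$ has no nonzero finite-dimensional representation, all its primitive quotients are Effros--Shen algebras. Then no quotient of $\fQ$ contains a nonzero abelian projection. A unital AF algebra with this property is approximately divisible \cite[\S4]{bkr}, and hence $\JS$-stable \cite[Theorem 2.3]{tow}. Apply Corollary~\ref{cor:Z}.
\end{proof}

\begin{theorem}
A primitive quotient of $\fM_1$ is finitely presented iff its word problem is decidable. For $\mathfrak F_\theta$, both conditions hold iff $\theta$ is computable.
\end{theorem}

\begin{proof}
The matrix and Behncke--Leptin quotients have decidable word problem \cite[Theorem 8.1]{mun}. Matrix algebras are finitely presented by their matrix units. For $\mathcal A_{k,q}$ take $h,t,e$ subject to \eqref{eq:K}, a system of $q\times q$ matrix units $f_{ij}$ commuting with them, and $v_1,\dots,v_k$, with the equations
\[
\sum_if_{ii}h=h,\qquad v_i^*v_j=\delta_{ij}\,ef_{11},\qquad\sum_if_{ii}+\sum_jv_jv_j^*=1 .
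\]
By \eqref{eq:Kmodel}, every solution is the sum of a multiple of the defining representation and a multiple of the $q$-dimensional one. So $\mathcal A_{k,q}$ is finitely presented.

Let $\theta$ be a computable irrational. We can locate $\theta$ among the rational breakpoints of $|\mathsf f_\phi-\mathsf f_\psi|$. This function vanishes at $\theta$ iff its linear piece there is zero. So the word problem of $\mathfrak F_\theta$ is decidable. Next, if the word problem is decidable, then $\mathfrak F_\theta$ is finitely presented by Theorem~\ref{thm:quot}.

Finally, let $\mathfrak F_\theta$ be finitely presented, and let $\tau$ be its unique tracial state. By (F3) there is a computable projection $p$ with $\tau(p)=\theta$. Every bounded tracial functional is a multiple of $\tau$. By the Hahn--Banach theorem, $p-\theta1$ lies in the closed span of the commutators. So for rational $r$ and $\eta>0$, we have $|\theta-r|<\eta$ iff $\|p-r-\sum_j[y_j,y'_j]\|<\eta$ for some rational points $y_j,y'_j$. This condition is r.e., so $\theta$ is computable.
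\end{proof}

The next result is the Novikov--Boone theorem for Mundici's word problem. It strengthens \cite[Theorem 8.3]{mun}.

\begin{theorem}
Some finitely presented quotient of $\fM_1$ has a G\"odel incomplete word problem.
\end{theorem}

\begin{proof}
Let $W\subseteq\mathbb N$ be r.e.\ and undecidable. Put $\theta=1/\sqrt2$ and $\theta_n=\theta+2^{-n-2}$. Let $\mathfrak i$ be the ideal of McNaughton functions vanishing on the closed set $\Omega=\{\theta\}\cup\{\theta_n:n\notin W\}$, and let $\fQ$ be the corresponding quotient.

Given $\phi$, we can decide whether $\mathsf f_\phi(\theta)=0$. If so, we can compute a neighbourhood of $\theta$ on which $\mathsf f_\phi$ vanishes, and then the finite set $N_\phi=\{n:\mathsf f_\phi(\theta_n)\ne0\}$. In that case $\mathsf f_\phi\in\mathfrak i$ iff $N_\phi\subseteq W$. So the word problem of $\fQ$ is r.e.

McNaughton functions separate points from closed sets. So for each $n$ we can find by search a formula $\phi$ with $\mathsf f_\phi(\theta)=0$ and $N_\phi=\{n\}$. Then $\mathsf f_\phi\in\mathfrak i$ iff $n\in W$, and the word problem is undecidable.

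Since $\Omega$ is closed and has no rational point, at each rational some member of $\mathfrak i$ is nonzero. Thus $\fQ$ has no nonzero finite-dimensional representation. By Theorem~\ref{thm:quot} it is finitely presented.
\end{proof}

\section{Concluding Remarks}

For a group, finite presentability does not depend on the finite generating set. In a C*-algebra a new generator may be an infinite series in the old ones, and the series $\sum_nu_j(n)\otimes h_n$ record an entire computation. This is why the passage from a recursive to a finite presentation can leave the algebra unchanged. Our proof needs a tensor decomposition, and we do not know how far this can be avoided.

\begin{problem}
Is every recursively presented unital AF algebra without nonzero finite-dimensional representations finitely presented? Is the reduced C*-algebra of the free group on two generators finitely presented?
\end{problem}

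\end{document}
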